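\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\En}{\mathcal E}
\newcommand{\In}{\mathcal I}
\newcommand{\Sq}{\mathcal Q}
\newcommand{\de}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\title[Maximally localized Wannier functions without periodicity]
{Non-periodic insulators, almost commuting matrices and maximally localized Wannier functions}
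\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Fermi projector of a finite, arbitrarily disordered insulator which extends in at most two directions, such as a planar sample, a film or a wire. We prove that every minimizer of the Marzari--Vanderbilt functional is exponentially localized, with constants independent of the size of the sample and of the number of electrons. The proof rests on a dimension-free matrix inequality: a normal matrix which is closest to $T$ in the Hilbert--Schmidt norm lies within $C\|[T,T^*]\|^{1/2}$ of $T$ in the operator norm. This also gives a self-contained variational proof of Lin's theorem with the optimal exponent.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

The occupied states of an insulator form the range of a spectral projector $P$. The standard way to represent them by localized orbitals is to choose the orthonormal basis $w_1,\dots,w_m$ of $\Ran P$ which minimizes
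\begin{equation}\label{FMV}
F_{MV}(w)=\sum_{a=1}^m\int|x-r_a|^2|w_a(x)|^2,\qquad r_a=\int x\,|w_a(x)|^2 .
\end{equation}
The minimizers are called Foster--Boys orbitals in chemistry \cite{FB} and \emph{maximally localized Wannier functions} in physics. Marzari and Vanderbilt \cite{MV} formulated the problem both for crystals and for finite systems, and conjectured that the minimizers decay exponentially.

For crystals the conjecture was proved by Panati and Pisante \cite{PP} in dimension $d\le2$, and in dimension three for at most three bands. The last restriction comes from a Liouville theorem for harmonic maps into the unitary group, which Krantz \cite{Kr} has now obtained for all compact Lie groups. This approach needs a Brillouin zone and a fixed number of bands.

Neither is available for a disordered sample or a large molecule. Here the question is whether the decay is \emph{uniform in the size of the system}. The functional only controls a sum of $m$ spreads, so a minimizer might sacrifice a few orbitals in order to improve the others. Poorly localized outliers are indeed seen in computations, and have motivated other functionals \cite{JHKJ}. If a single coordinate is localized, the minimizers are the eigenfunctions of $Px_1P$, and Cornean, Nenciu and Nenciu \cite{CNN} proved their exponential decay for quasi one-dimensional systems. In two dimensions, \emph{some} exponentially localized basis has been constructed under a spectral hypothesis \cite{LSW}, and recently by Bols \cite{Bo} for every exponentially local lattice projector with vanishing Chern number. These constructions give no information on the minimizers of \eqref{FMV}. To our knowledge, even a size-independent bound on their individual spreads was not known.

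In this paper we prove the conjecture, uniformly in the size, for all finite insulators in $\R^d$ which extend in at most two directions (Theorem \ref{main}). Every minimizer satisfies
\[
\int e^{2\beta|x-r_a|}|w_a(x)|^2\le 8d\qquad\text{for all }a,
\]
where $\beta>0$ depends only on $d$, on the decay constants of $P$ and on the thickness of the sample. We assume no periodicity, no time-reversal symmetry, no smallness and no bound on the density of electrons. Non-periodic samples which are large in three directions are not covered, see Remark \ref{bulk}.

The main step concerns matrices. Minimizing \eqref{FMV} amounts to finding commuting matrices $D_j$ which are closest to $X_j=Px_jP$ in the Hilbert--Schmidt norm \cite{MV,GFS}. For two arbitrary self-adjoint matrices, real or complex, we show that every closest commuting pair satisfies the \emph{operator norm} bound
\begin{equation}\label{introLin}
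\|X_1-D_1\|+\|X_2-D_2\|\le C\,\|[X_1,X_2]\|^{1/2}
\end{equation}
with an absolute constant (Theorem \ref{matrix}). That almost commuting self-adjoint matrices are close to some commuting pair is Lin's theorem \cite{Li}, see also \cite{FR,Ha}, and \cite{LS,Her} for versions with symmetries. The existence of some pair satisfying \eqref{introLin} is due to Kachkovskiy and Safarov \cite{KS}, and the relevance of such results to Wannier functions was pointed out in \cite{HL}. What is new in \eqref{introLin} is that the least squares solution always does the job. Earlier estimates for the least squares problem, such as \cite{GB,BK}, concern the value of the minimum. We use none of these results, so we obtain in particular a new proof of Lin's theorem with the optimal exponent.

As in \cite{PP}, our guide is the regularity theory of harmonic maps, and in particular the use of the second variation in \cite{SU}. The Euler--Lagrange equation says that $A=X-D$ is divergence free with respect to the derivations $[D_j,\cdot\,]$. In two dimensions $A$ therefore has a stream function $\zeta$. This is the $\Delta H$ form of Gabriel and Ruhe \cite{Ga,Ru}, and it parallels the conservation laws of H\'elein \cite{He}. We test the second variation with $\zeta f+f\zeta$, where $f$ is a projector which almost commutes with $D$. Two such variations have a negative inner product, up to errors which we control by comparing $D$ with its conjugates under reflections. If $\|A\|$ were large, different length scales would yield many variations of controlled norm with uniformly negative inner products. This is impossible for a nonnegative form. The projectors that we use, and the averaging over scales, are modelled on Voiculescu's diagonalization of normal operators modulo the Hilbert--Schmidt class \cite{Vo}. Once $A$ is bounded, exponential decay follows from an analytic regularity argument.

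\section{Fermi projectors of finite insulators}

Let $d\ge2$ and $\mathcal H=L^2(\R^d,\nu)\otimes\C^{n_0}$, where $\nu$ is a $\sigma$-finite Borel measure. This includes continuum and tight-binding models, and all integrals in $x$ are taken with respect to $\nu$. We consider an orthogonal projector $P$ of finite rank $m\ge1$ with the following properties.
\begin{enumerate}
\item[$\mathrm{(P_1)}$] There are $\gamma>0$ and $K\ge1$ such that, for all $h\in\R^d$ with $|h|\le\gamma$, the range of $P$ lies in the domain of $e^{h\cdot x}$ and $\|e^{h\cdot x}Pe^{-h\cdot x}\|\le K$.
\item[$\mathrm{(P_2)}$] There is $\ell_\perp\ge0$ such that $\|Px_jP\|\le\ell_\perp$ for $3\le j\le d$.
\end{enumerate}
For $d=2$ the second condition is void and we put $\ell_\perp=0$. Our estimates will depend on $P$ only through $\gamma$, $K$ and $\ell_\perp$. We recall the Combes--Thomas argument \cite{CT}, which shows that a spectral gap controls the first two.

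\begin{proposition}\label{CT}
Let $H=(-i\nabla-\mathcal A)^2+V$ on an open set $\Omega\subset\R^d$, with Dirichlet conditions, $\mathcal A\in L^2_{\rm loc}$ and $V\in L^1_{\rm loc}$ real, and $V_-\le\frac12(-i\nabla-\mathcal A)^2+E_0$ in the sense of forms. Assume that $H$ has no spectrum in $(E_F,E_F+E_g)$, where $E_g>0$, and that $P=\mathbf 1_{(-\infty,E_F]}(H)$ has finite rank. Then $\mathrm{(P_1)}$ holds with constants depending only on $E_0,E_F,E_g$. If $\Omega\subset\R^2\times[-\ell_\perp,\ell_\perp]^{d-2}$, then $\mathrm{(P_2)}$ holds.
\end{proposition}

\begin{proof}
Let $\phi$ be bounded with $|\nabla\phi|\le\gamma\le1$. The forms of $e^\phi He^{-\phi}$ and $H$ differ by at most $C\gamma(H+E_0+1)$. On the contour at distance $E_g/2$ from $[-E_0,E_F]$, the norm of $(H+E_0+1)(H-z)^{-1}$ is bounded in terms of $E_0,E_F,E_g$. For small $\gamma$, a Neumann series and the Riesz formula give $\|e^\phi Pe^{-\phi}\|\le K$. Now take for $\phi$ the truncations of $h\cdot x$ and use Fatou's lemma. Since the rank is finite, every vector in $\Ran P$ is the image of a compactly supported function, and $\mathrm{(P_1)}$ follows. The last claim is obvious.
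\end{proof}

\section{The localization functional and commuting matrices}

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the unnormalized Hilbert--Schmidt norm. The norm of a tuple is the Euclidean norm of the norms of its components. The symbol $\ls$ and the letters $C,c$ stand for constants which depend only on $d$.

\subsection{Existence of minimizers}

\begin{definition}
A system of \textbf{maximally localized Wannier functions} for $P$ is a minimizer of \eqref{FMV} among the orthonormal bases of $\Ran P$. If $P$ commutes with complex conjugation, we also admit the minimizers among real orthonormal bases.
\end{definition}

Minimizers exist by compactness. To reformulate the problem, let $X=(X_1,\dots,X_d)$ be self-adjoint operators on a finite-dimensional real or complex Hilbert space. For a tuple $D$ of commuting self-adjoint operators put
\begin{equation}\label{energy}
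\En(D)=\sum_{j=1}^d\|X_j-D_j\|_2^2 .
\end{equation}
Among the tuples which are diagonal in a given orthonormal basis $w$, the unique best one is $D^w$, defined by $D^ww_a=r_aw_a$ with $r_a=\ip{w_a}{Xw_a}\in\R^d$. For $X_j=Px_jP$ acting on $\Ran P$, or on the real functions in $\Ran P$, we have
\begin{equation}\label{spread}
\|(x-r_a)w_a\|^2=\|(1-P)x\,w_a\|^2+\|(X-D^w)w_a\|^2 .
\end{equation}
Thus $F_{MV}(w)=\|(1-P)xP\|_2^2+\En(D^w)$, and $w$ minimizes $F_{MV}$ if and only if $D^w$ minimizes $\En$.

Until the end of Section \ref{sec:bound}, $X$ is arbitrary and $D=D^w$ is a minimizer of $\En$.

\subsection{The Euler--Lagrange equation and the second variation}

For skew-adjoint $\psi$, the first derivative of $\En(e^{t\psi}De^{-t\psi})$ at $t=0$ is $-2\sum_j\tr(\psi[D_j,X_j])$. Hence
\begin{equation}\label{EL}
\sum_{j=1}^d[D_j,X_j]=0 .
\end{equation}
The second derivative is $2\,\In(\psi,\psi)$, where
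\begin{equation}\label{index}
\In(\psi,\varphi)=\sum_{j=1}^d\tr\big([X_j,\psi][D_j,\varphi]\big)=-\sum_{j=1}^d\tr\big(\psi\,[X_j,[D_j,\varphi]]\big).
\end{equation}
On skew-adjoint operators this real bilinear form is symmetric, by \eqref{EL} and the Jacobi identity. It is \emph{nonnegative} by minimality.

\subsection{Comparison with reflections}

\begin{lemma}\label{reflect}
Let $y\in\R^d$ be a joint eigenvalue of $D$ and put $S=\sum_{j=1}^d(X_j-y_j)(D_j-y_j)$. Let $\chi$ be the spectral projector of $D$ for a set of diameter at most $\rho$ which contains $y$, where $\rho>0$. Then $S=S^*\ge0$ and, for every vector $v$,
\begin{align}
|\ip v{(X-y)v}|&\ls\|v\|\ip v{Sv}^{1/2}+|\ip v{(D-y)v}|,\label{R1}\\
\|\chi(X-y)\chi\|&\ls\rho,\label{R2}\\
\|\chi(X-y)v\|^2&\ls\ip v{Sv}+\rho\,|\ip v{(D-y)v}|+\rho^2\|v\|^2.\label{R3}
\end{align}
\end{lemma}

\begin{proof}
We may assume $y=0$. By \eqref{EL}, $S$ is self-adjoint. For a commuting tuple $D'$, a unit vector $n$ and the reflection $U=1-2nn^*$, one computes
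\begin{equation}\label{house}
\En(UD'U)-\En(D')=8\re\ip{Xn}{D'n}-8\ip n{Xn}\cdot\ip n{D'n},
\end{equation}
where $\ip{Xn}{D'n}=\sum_j\ip{X_jn}{D_j'n}$. Suppose that $D'e=0$ for a unit vector $e$. Moving the eigenvalue of $UD'U$ on $Ue$ from $0$ to $\ip{Ue}{XUe}$ lowers $\En$ by $|\ip{Ue}{XUe}|^2$. By minimality, this number is at most $\En(UD'U)-\En(D)$.

Let $u\perp e$ be a unit vector and put
\[
x_e=\ip e{Xe},\quad x_u=\ip u{Xu},\quad b=\re\ip e{Xu},\quad p=\ip u{D'u},\quad q=\re\ip{Xu}{D'u}.
\]
Choose $n=\sqrt{1-t}\,e\mp\sqrt t\,u$ with $0\le t\le\frac12$, so that $Ue=(2t-1)e\pm2\sqrt{t(1-t)}\,u$. Averaging over the two signs gives
\begin{multline}\label{twoplane}
\big|(1-2t)^2x_e+4t(1-t)x_u\big|^2+16t(1-t)(1-2t)^2|b|^2\\
\le\En(D')-\En(D)+8tq-8t\,p\cdot\big((1-t)x_e+tx_u\big).
\end{multline}

First take $D'=D$ and a unit vector $e=e_0$ with $De_0=0$. The choices $t=0$, $t\to0$ and $t=\frac12$ give, in turn,
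\[
x_e=0,\qquad 2|b|^2\le q,\qquad |x_u|\le2q^{1/2}+2|p| .
\]
Up to a phase, any $v$ has the form $c_0e_0+c_1u$ with $c_0,c_1\ge0$. Since $Se_0=0$, we have $\ip v{Sv}=c_1^2q$, $\ip v{Dv}=c_1^2p$ and $\ip v{Xv}=2c_0c_1b+c_1^2x_u$. This proves $S\ge0$ and \eqref{R1}.

Let $k$ be the maximum of $|\ip v{Xv}|$ over unit vectors $v\in\Ran\chi$. For such vectors $\ip v{Sv}\ls k\rho$. So \eqref{R1} gives $k\ls(k\rho)^{1/2}+\rho$, which implies \eqref{R2}.

By \eqref{R2} and $S\ge0$, it suffices to prove \eqref{R3} for a unit vector $v=u$ with $\chi u=0$. Let $e\in\Ran\chi$ be any unit vector. There is a reflection $U_0$ in a vector of $\Ran\chi$ which maps a multiple of $e_0$ to $e$. Take $D'=U_0DU_0$. Then $D'e=0$ and $D'u=Du$, while \eqref{house} and \eqref{R2} give $\En(D')-\En(D)\ls\rho^2$ and $|x_e|\ls\rho$. With $t=\rho/(4\rho+4|x_u|)$, inequality \eqref{twoplane} and then \eqref{R1} yield
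\[
|b|^2\ls\rho^2+\rho|x_u|+q+\rho|p|\ls\rho^2+q+\rho|p| .
\]
Taking the supremum over $e$ proves \eqref{R3}.
\end{proof}

\section{Operator norm bounds for minimizers}\label{sec:bound}

This section is devoted to the following result.

\begin{theorem}\label{matrix}
Let $X_1,\dots,X_d$ be Hermitian, or real symmetric, matrices of any size. Let $D$ minimize \eqref{energy} among commuting tuples of the same kind. Then
\[
\|X-D\|\le C_d\Big(\|[X_1,X_2]\|^{1/2}+\sum_{j=3}^d\|X_j\|\Big).
\]
\end{theorem}

Taking $d=2$ and $T=X_1+iX_2$, we get the statement in the abstract.

\begin{corollary}
If $N$ is a normal matrix closest to $T\in M_m(\C)$ in the Hilbert--Schmidt norm, then $\|T-N\|\le C\|[T,T^*]\|^{1/2}$, with $C$ independent of $m$.
\end{corollary}

Put $F=[X_1,X_2]$ and $A=(X_1-D_1,X_2-D_2)$. By homogeneity we may assume
\begin{equation}\label{normal}
\|F\|\le1,\qquad\|D_j\|\le\|X_j\|\le1\quad(j\ge3),
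\end{equation}
and we have to prove $\|A\|\ls1$.

\subsection{Dyadic scales and the stream function}

Let $z_a\in\R^2$ consist of the first two coordinates of $r_a$, and put $z_{ab}=z_a-z_b$ and $T_{ab}=\ip{w_a}{Tw_b}$. For $Z\subset\R^2$, let $\chi_Z$ project onto the span of the $w_a$ with $z_a\in Z$. We use the commuting derivations
\[
\de_jT=[D_j,T],\qquad\de=(\de_1,\de_2),\qquad\de^\perp=(-\de_2,\de_1),\qquad\Delta=\de_1^2+\de_2^2 .
\]
A derivation acts only on the factor next to it, and a dot between operators denotes a sum over $j=1,2$. Since $\tr\de_jT=0$, we can integrate by parts under the trace.

The \emph{scales} $\rho,\sigma,\ell$ range over $\{1,2,4,\dots\}$. Let $\Sq_\rho$ be the partition of $\R^2$ into dyadic squares of side $\rho$, and let $3Q$ be the union of $Q$ and its eight neighbours. Define
\[
T^{<\rho}=\sum_{Q\in\Sq_\rho}\chi_{3Q}T\chi_Q,\qquad T^{(\ell)}=T^{<2\ell}-T^{<\ell},\qquad T^{>\rho}=T-T^{<\rho}=\sum_{\ell\ge\rho}T^{(\ell)} .
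\]
These truncations commute with $\de$ and with taking adjoints. The matrices $T^{(\ell)}$ have disjoint supports, on which $\ell\le|z_{ab}|\ls\ell$. We call $T$ \emph{$\rho$-local} if $T_{ab}=0$ unless $|z_{ab}|\ls\rho$. In that case $\|T\|\ls\max_{Q,Q'\in\Sq_\rho}\|\chi_QT\chi_{Q'}\|$ and $\|\de T\|\ls\rho\|T\|$.

If $Q\in\Sq_\ell$ and $T=(1-\chi_{3Q})T\chi_Q$, then
\begin{equation}\label{sylv}
\ell\,\|T\|\le2\,\|(\de_1\pm i\de_2)T\| .
\end{equation}
Indeed, place the origin at the centre of $Q$ and let $Y=D_1\pm iD_2$. Then $\|YT\|\ge\frac32\ell\|T\|$ and $\|TY\|\le\ell\|T\|$. Since $\Delta=(\de_1+i\de_2)(\de_1-i\de_2)$, it follows that for every $T$
\begin{equation}\label{sylv2}
\|\de T^{(\ell)}\|\ls\ell^{-1}\|\Delta T\| .
\end{equation}

With $(z_1,z_2)^\perp=(-z_2,z_1)$, define skew-adjoint operators by
\[
\zeta_{ab}=\frac{z_{ab}^\perp\cdot A_{ab}}{|z_{ab}|^2},\qquad\vartheta_{ab}=\frac{z_{ab}\cdot A_{ab}}{|z_{ab}|^2},
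\]
the entries being zero when $z_{ab}=0$. On all other entries $A=\de^\perp\zeta+\de\vartheta$. The definition of $F$ and \eqref{EL} give
\begin{equation}\label{hodge}
\Delta\zeta=\de^\perp\cdot A=F-[A_1,A_2],\qquad\Delta\vartheta=\de\cdot A=-\sum_{j\ge3}[D_j,X_j].
\end{equation}
In particular $\vartheta=0$ if $d=2$. By \eqref{normal} and \eqref{R2}, $\|\chi_ZA\chi_Z\|\ls\ell$ whenever $Z$ has diameter $\ls\ell$. Together with \eqref{sylv}--\eqref{hodge}, this yields
\begin{equation}\label{basic}
\|A^{<\ell}\|\ls\ell,\qquad\|\de\vartheta^{(\ell)}\|\ls\ell^{-1},\qquad\|\de\zeta^{(\ell)}\|\ls\ell,\qquad\|\zeta^{(\ell)}\|\ls1 .
\end{equation}

At scale $\rho$ we split
\[
A=\de^\perp\alpha_\rho+E^\rho,\qquad\alpha_\rho=\zeta^{>\rho},\qquad E^\rho=A^{<\rho}+\sum_{\ell\ge\rho}\de\vartheta^{(\ell)} .
\]
Two consequences of \eqref{basic} will be used repeatedly:
\begin{equation}\label{pieces}
\begin{gathered}
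E^\rho\text{ is a sum over $\ell\ge\rho$ of $\ell$-local operators of norm}\ls\rho^2/\ell;\\
\alpha_\sigma-\alpha_\rho\text{ is $\rho$-local and of norm}\ls\log(2\rho/\sigma)\text{ if }\sigma\le\rho .
\end{gathered}
\end{equation}
Write $\alpha=\alpha_\rho$ and $E=E^\rho$. Since $[A_1,A_2]=A\cdot\de\alpha-\de\alpha\cdot E+[E_1,E_2]$, the first equation in \eqref{hodge} and its adjoint become
\begin{equation}\label{eq}
\Delta\alpha+A\cdot\de\alpha=F_\rho+\de\alpha\cdot E,\qquad
\de\alpha\cdot A=\Delta\alpha-F_\rho+E\cdot\de\alpha .
\end{equation}
Here $F_\rho=F-\de^\perp\cdot A^{<\rho}-[E_1,E_2]$, so that $\|F_\rho\|\ls\rho^2$.

A \emph{$\rho$-projector} is an orthogonal projector $f$ which commutes with $\chi_Q$ for all $Q\in\Sq_\rho$. We denote by $f^+$ the $\rho$-projector onto $\Ran f+D_1\Ran f+D_2\Ran f$. Then
\[
\rank f^+\le3\rank f,\qquad\de f=f^+(\de f)f^+,\qquad\|\de f\|\ls\rho .
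\]
The $\rho$-projector \emph{generated} by a vector $v$ is the one onto the span of $\{\chi_Qv:Q\in\Sq_\rho\}$. It has rank at most one in each square, however many centres the square contains.

For $|t|\le1$ we use two weighted norms at scale $\rho$:
\[
\|T\|_{(t)}^2=\sum_{a,b}\Big(1+\frac{|z_{ab}|}\rho\Big)^{2t}|T_{ab}|^2,\qquad|T|_t=\max_{Q\in\Sq_\rho}\|\omega_Q^t\,T\chi_Q\|,
\]
where $\omega_Qw_a=(1+\dist(z_a,Q)/\rho)w_a$. The first is invariant under adjoints. For a $\rho$-projector $f$,
\begin{equation}\label{dual}
|\tr(TT')|\le\|T\|_{(-t)}\|T'\|_{(t)},\qquad\|Tf\|_{(t)}\ls(\rank f)^{1/2}|T|_t .
\end{equation}
The weights change by a bounded factor between nearby squares. Hence multiplying $T$ on either side by a $\rho$-local operator $B$ increases both norms by a factor $\ls\|B\|$. If $B$ is $\ell$-local with $\ell\ge\rho$, comparison with the weights at scale $\ell$ gives the factor $(\ell/\rho)^{|t|}\|B\|$. This holds for multiplication on either side in the first norm, and on the left in the second. We fix
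\[
\theta=\tfrac18,\qquad\tau=\tfrac\theta4,\qquad s=1-\tau .
\]
By \eqref{pieces}, for $|t|\le s$ and $\sigma\le\rho$ the corresponding multiplications by $E^\sigma$ cost a factor $\ls\sigma$.

\subsection{Estimates on the stream function}

Let $\mu\ge1$ be the least number such that
\begin{equation}\label{mu}
\|gAf\|_2\le\mu\,\rho\,(\rank f\cdot\rank g)^{1/4}
\end{equation}
for all scales $\rho$ and all $\rho$-projectors $f,g$. It is finite, since $\mu\le1+\|A\|$. Put $M=\mu^{1/4}$. We keep track of $M$ until Proposition \ref{energybound} shows that it is bounded.

Let $\rho\le\ell$, and let $Z\subset Z'$ have diameters $\ls\rho$ and $\ls\ell$. Vectors in $\Ran\chi_Z$ and $\Ran\chi_{Z'}$ generate $\rho$-projectors of ranks $\ls1$ and $\ls(\ell/\rho)^2$. So \eqref{mu} and \eqref{R2} give the Morrey type estimate
\begin{equation}\label{morrey}
\|\chi_{Z'}A\chi_Z\|\ls\min\{\ell,\ \mu(\rho\ell)^{1/2}\}\le M\ell^{1-\theta}\rho^\theta .
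\end{equation}

In the next lemma $A$ and $E$ stand for arbitrary components.

\begin{lemma}\label{stream}
At every scale $\rho$, with $\alpha=\alpha_\rho$, $E=E^\rho$ and $Q\in\Sq_\rho$,
\begin{gather}
|\alpha|_0\ls M,\qquad|\alpha^2|_0\ls M^2,\qquad|A|_{-s}\ls M\rho,\qquad|AE|_{-s}\ls M\rho^2,\label{S1}\\
|A\alpha|_{-s}+|\alpha A|_{-s}+\|\chi_Q\alpha A\alpha\chi_Q\|\ls M^2\rho .\label{S2}
\end{gather}
\end{lemma}

\begin{proof}
Dividing $X$ and $D$ by $\rho$ preserves \eqref{normal}, \eqref{mu} and $\zeta$. So we may assume $\rho=1$. Fix $Q\in\Sq_1$ with $\chi_Q\ne0$. Let $Q_\ell\in\Sq_\ell$ contain $Q$, and put $\chi_\ell=\chi_{3Q_\ell}$ and $\omega=\omega_Q$. Note that $E\chi_Q$ is a sum of operators with range in $\Ran\chi_{2\ell}$ and norm $\ls1/\ell$.

\emph{Step 1: proof of \eqref{S1}.} We have $\chi_1\alpha\chi_Q=0$. By \eqref{sylv}, \eqref{basic} and \eqref{morrey},
\begin{equation}\label{shell}
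\|(\chi_{2\ell}-\chi_\ell)\alpha\chi_Q\|=\|\zeta^{(\ell)}\chi_Q\|\ls M\ell^{-\theta}.
\end{equation}
Hence $|\alpha|_\tau\ls M$. The same bound for $\alpha_\ell$ at scale $\ell$, together with \eqref{pieces}, gives $\|\omega^\tau\alpha\chi_\ell\|\ls M\ell^\tau\log2\ell$. Summing against \eqref{shell}, or against the pieces of $E\chi_Q$, we get
\begin{equation}\label{square}
|\alpha^2|_\tau\ls M^2,\qquad|\alpha E|_\tau\ls M .
\end{equation}
Next, by \eqref{morrey},
\[
\|\omega^{-s}A\chi_\ell\|\ls\sum_{\ell'}\ell'^{\,-s}\|\chi_{\ell'}A\chi_\ell\|\ls M\ell^{1-\theta}.
\]
This gives $|A|_{-s}+|AE|_{-s}\ls M$.

\emph{Step 2: the vectors $\alpha e$ have bounded $S$-energy.} The dyadic sums for \eqref{S2} would diverge, and we use Lemma \ref{reflect} instead. Translate $X$ and $D$ so that $y=0$ is a joint eigenvalue lying over $Q$. The components with $j\ge3$ remain bounded. As $v=\alpha e$ varies over the images of unit vectors $e\in\Ran\chi_Q$, put
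\[
q=\max\ip v{Sv},\quad p=\max|\ip v{Dv}|,\quad k=\max|\ip v{Xv}|,\quad b=\max\,\sup_\ell\ell^{\theta/2-1}\|\chi_\ell Xv\| .
\]
These numbers are finite. We claim that they are $\ls M^2$.

Split $v=v'+v''$ with $v'=\chi_\ell v$. By \eqref{shell} and \eqref{morrey},
\[
\|v''\|\ls M\ell^{-\theta},\qquad\|Dv'\|\ls M\ell^{1-\theta},\qquad\|\chi_\ell Xv'\|\ls M^2\ell^{1-\theta}\log2\ell .
\]
Thus $\ip{v'}{Sv'}\ls M^3\ell^{2-\theta}$. Since $S\ge0$, we get $\ip{v''}{Sv''}\ls q+M^3\ell^{2-\theta}$. Also $|\ip{v''}{Dv''}|\ls p+M^2\ell^{1-\theta}$. Applying \eqref{R3} to $v''$ and $\chi_\ell$, we find
\begin{equation}\label{b}
b\ls q^{1/2}+p^{1/2}+M^2 .
\end{equation}

Since $\de^\perp\alpha=A-E$, the definition of $b$ implies
\begin{equation}\label{pairing}
|\ip v{(\de_j\alpha)u}|\ls(b+M)\,\ell^{1-\theta/2}\|u\|\qquad(u\in\Ran\chi_\ell).
\end{equation}
For $j=1,2$ we have $D_jv=(\de_j\alpha)e+\alpha D_je$. Therefore $p\ls b+M^2$. The same formula and \eqref{eq} give
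\[
\sum_{j=1}^2X_jD_jv=F_1e+\sum_{j=1}^2(\de_j\alpha)(E_j+D_j)e+\sum_{j=1}^2X_j\alpha D_je .
\]
Take the inner product with $v$. The second term contributes $\ls b+M$, by \eqref{pairing} and the decomposition of $E\chi_Q$. The third contributes $\ls k$, because $\|\chi_Q\alpha X_j\alpha\chi_Q\|\le k$. Hence $q\ls M^2+b+k$. Finally, $k\ls Mq^{1/2}+p$ by \eqref{R1}. These inequalities imply $q+p+k\ls M^2+b$. Then \eqref{b} gives $b\ls M^2$, and the claim follows.

\emph{Step 3: proof of \eqref{S2}.} By Step 2, $\|\chi_Q\alpha A\alpha\chi_Q\|\ls k+p\ls M^2$ and $\|\chi_\ell A\alpha\chi_Q\|\ls M^2\ell^{1-\theta/2}$. Since $s>1-\theta/2$, the latter gives $|A\alpha|_{-s}\ls M^2$. For the remaining term we write
\[
\alpha A=\alpha E+\de^\perp(\alpha^2)-(A-E)\alpha
\]
and use \eqref{square} together with $|\de T|_{-s}\ls|T|_\tau$.
\end{proof}

\subsection{The stability inequality}

For a $\rho$-projector $f$, consider the skew-adjoint operator
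\[
\psi_{\rho,f}=\alpha_\rho f+f\alpha_\rho .
\]
In the real case all vectors and projectors below are real, so this is an admissible variation. The following computation is the core of the proof.

\begin{proposition}\label{core}
Let $\sigma\le\rho$, let $f$ be a $\rho$-projector of rank $n$, and let $g$ be a $\sigma$-projector of rank $N$. Put $\alpha=\alpha_\rho$ and $\xi=\alpha_\sigma$. Then
\[
\Big|\In(\psi_{\rho,f},\psi_{\sigma,g})+4\|g(\de\alpha)f\|_2^2\Big|\ls M^2n^{1/2}\Big(\rho J_1+\sigma\log\frac{2\rho}\sigma\,J_2\Big),
\]
where, with the weighted norms taken at scale $\rho$,
\begin{align*}
J_1&=\|g\,\de(\xi-\alpha)\,f\|_2+\rho\|g^+\alpha f^+\|_{(s)},\\
J_2&=\rho n^{1/2}+\sigma N^{1/2}+\|g^+Af\|_2+\rho\|g^+\alpha f\|_{(s)} .
\end{align*}
\end{proposition}

\begin{proof}
By scaling, let $\sigma=1$. Put $E=E^\rho$, $E'=E^1$, $\psi=\psi_{\rho,f}$ and $\lambda=\log2\rho$. Lemma \ref{stream}, together with \eqref{pieces} and $\de^\perp\xi=A-E'$, gives at scale $\rho$
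\begin{equation}\label{mixed}
\begin{gathered}
|\xi|_0+|\xi\alpha|_0\ls M^2\lambda,\qquad|\xi A|_{-s}+\|\chi_Q\alpha A\xi\chi_Q\|\ls M^2\rho\lambda,\\
|\de\alpha|_{-s}+|\de\xi|_{-s}+|(\de\xi)\alpha|_{-s}\ls M^2\rho,\qquad|(\de\alpha)E|_{-s}\ls M\rho^2 .
\end{gathered}
\end{equation}

\emph{Step 1: expansion.} The terms $j\ge3$ in \eqref{index} contribute $\ls\|\psi\|_2\|\psi_{1,g}\|_2\ls M^2(nN)^{1/2}$, which is admissible. The terms $j=1,2$ involve the operator
\[
\mathcal LT=\Delta T+A\cdot\de T-\de T\cdot A,
\]
which commutes with taking adjoints. Since $\psi_{1,g}=\xi g-(\xi g)^*$, they contribute $-2\re\tr(\psi\,\mathcal L(\xi g))$. The Leibniz rule and the first equation in \eqref{eq} for $\xi$ give $\mathcal L(\xi g)=-G+\mathcal R$, where
\[
G=\sum_{j=1}^2(\de_j\xi)\,g\,(\de_j^\perp\xi),\qquad
\mathcal R=F_1g+\xi\Delta g+\de\xi\cdot B+\sum_{j=1}^2[A_j,\xi\,\de_jg],
\]
and $B=E'g+2\de g-gE'$. As $G$ is skew-adjoint, the contribution equals
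\begin{equation}\label{expansion}
4\re\tr(f\alpha G)-2\re\big(\tr(f\alpha\mathcal Rf)+\tr(f\mathcal R\alpha f)\big).
\end{equation}

\emph{Step 2: the remainder.} The terms $F_1g$ and $\xi\Delta g$ contribute $\ls M^2\lambda n$, by \eqref{S1} and \eqref{pieces}. For the others we use \eqref{dual}, the identity $\de g=g^+(\de g)g^+$, and the boundedness of multiplication by $g$, $\de g$ and $E'$. Omitting the index $j$,
\begin{align*}
|\tr(f\alpha(\de\xi)Bf)|&\ls\|(\de\xi)\alpha f\|_{(-s)}\|f\|_{(s)},\\
|\tr(f(\de\xi)B\alpha f)|&\ls\|(\de\xi)f\|_{(-s)}\|g^+\alpha f\|_{(s)}+\|g(\de\xi)f\|_2\|\alpha f\|_2,\\
|\tr(f\alpha A\xi(\de g)f)|&\ls n\max_{Q\in\Sq_\rho}\|\chi_Q\alpha A\xi\chi_Q\|,\\
|\tr(fA\xi(\de g)\alpha f)|&\ls\|\xi Af\|_{(-s)}\|g^+\alpha f\|_{(s)},\\
|\tr(f\alpha\xi(\de g)Af)|&\ls\|\xi\alpha f\|_2\|g^+Af\|_2,\\
|\tr(f\xi(\de g)A\alpha f)|&\ls\|g^+\xi f\|_{(s)}\|A\alpha f\|_{(-s)} .
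\end{align*}
In the third line we used that $f$ and $\de g$ commute with each $\chi_Q$. Moreover,
\[
\|g(\de\xi)f\|_2\ls\|gAf\|_2+n^{1/2},\qquad\|g^+\xi f\|_{(s)}\ls\|g^+\alpha f\|_{(s)}+\lambda n^{1/2}.
\]
By \eqref{dual}, \eqref{mixed} and Lemma \ref{stream}, each of the six lines is $\ls M^2\lambda n^{1/2}J_2$.

\emph{Step 3: the main term.} Put $h=g\alpha f$. Then $g(\de^\perp\xi)f=\de^\perp h+\Theta$, where
\[
\Theta=g\,\de^\perp(\xi-\alpha)\,f-(\de^\perp g)\alpha f-g\alpha(\de^\perp f).
\]
We have $\Theta=\Theta f^+$ and $\|\Theta\|_{(s)}+\rho\|h\|_{(s)}\ls J_1$. Write $\approx$ for equality up to an error $\ls M^2\rho n^{1/2}J_1$. Since $\|(\de\xi)\alpha f^+\|_{(-s)}\ls M^2\rho n^{1/2}$, the contribution of $\Theta$ is such an error. Integrating by parts and using $\de^\perp\cdot\de=0$, we obtain
\[
\tr(f\alpha G)\approx\tr(\alpha\,\de\xi\cdot\de^\perp h)=-\tr\big((\de^\perp\alpha\cdot\de\xi)h\big)=\tr\big((\de\alpha\cdot\de^\perp\xi)h\big).
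\]
By the second equation in \eqref{eq},
\[
\de\alpha\cdot\de^\perp\xi=\Delta\alpha+Y,\qquad Y=-F_\rho+E\cdot\de\alpha-\de\alpha\cdot E' .
\]
By \eqref{mixed}, $|Y^*|_{-s}\ls M^2\rho^2$. Hence $|\tr(Yh)|\le\|Y^*f\|_{(-s)}\|h\|_{(s)}$ is again an admissible error. A second integration by parts gives
\[
\tr\big((\Delta\alpha)h\big)=-\tr(\de\alpha\cdot\de h)\approx-\sum_{j=1}^2\tr\big((\de_j\alpha)g(\de_j\alpha)f\big)=-\|g(\de\alpha)f\|_2^2 .
\]
Here the terms with $\de g$ and $\de f$ are estimated like $\Theta$, and the last equality holds because $\de_j\alpha$ is self-adjoint. Inserting this in \eqref{expansion} completes the proof.
\end{proof}

Taking the two scales equal, we can close the estimate on $\mu$.

\begin{proposition}\label{energybound}
One has $\mu\ls1$. Moreover, for $\rho$-projectors $f,g$ and the weighted norm at scale $\rho$,
\[
\|g\alpha_\rho f\|_{(1)}\ls(\rank f\cdot\rank g)^{1/4}.
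\]
\end{proposition}

\begin{proof}
Let the ranks be $n$ and $N$. By symmetry we may assume $n\le N$. With $\alpha=\alpha_\rho$, the Leibniz rule and \eqref{S1} give
\begin{equation}\label{H1}
\rho\|g\alpha f\|_{(1)}\ls\rho\|g\alpha f\|_2+\|\de(g\alpha f)\|_2\ls\|gAf\|_2+M\rho n^{1/2}\ls\mu\rho(nN)^{1/4}.
\end{equation}
The same bound holds with $f^+$ or $g^+$ in place of $f$ or $g$. So in Proposition \ref{core} with $\sigma=\rho$ we have $J_1+J_2\ls\mu\rho N^{1/2}$, and
\[
\Big|\In(\psi_{\rho,f},\psi_{\rho,g})+4\|g(\de\alpha)f\|_2^2\Big|\ls\mu^{3/2}\rho^2(nN)^{1/2}.
\]
For $g=f$ this implies $\In(\psi_{\rho,f},\psi_{\rho,f})\ls\mu^{3/2}\rho^2n$, and likewise for $g$. Since $\In$ is nonnegative, the Cauchy--Schwarz inequality bounds the mixed term. We conclude that
\[
\|gAf\|_2^2\ls\|g(\de\alpha)f\|_2^2+\rho^2n\ls\mu^{3/2}\rho^2(nN)^{1/2}.
\]
By the definition of $\mu$, this means $\mu^2\ls\mu^{3/2}$. Hence $\mu\ls1$, and \eqref{H1} gives the second claim.
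\end{proof}

\subsection{Averaging over scales}

\begin{proof}[Proof of Theorem \ref{matrix}]
Put $R=\|A\|$ and assume $R\ge1$. By \eqref{hodge}, $\|\Delta\zeta\|+\|\Delta\vartheta\|\ls R^2$. So \eqref{sylv2} gives $\|A^{>L}\|\ls R^2/L$ at every scale $L$. Fix $L$ with $R\le L\ls R$ and $\|A^{<L}\|\ge R/2$. Since $A^{<L}$ is $L$-local, there are $Q\in\Sq_L$, a unit vector $v\in\Ran\chi_{3Q}$ and $j\in\{1,2\}$ such that
\begin{equation}\label{witness}
|\ip v{A_jv}|\ge c_0R,
\end{equation}
where $c_0>0$ is an absolute constant.

For each scale $\rho\le R$, let $f_\rho$ be the $\rho$-projector generated by $v$, and put $\psi_\rho=\psi_{\rho,f_\rho}$. Then
\[
f_\rho v=v,\qquad\rank f_\rho\ls(R/\rho)^2,\qquad f_\rho^+\le\Pi:=f_1^+ .
\]
Define
\[
\varepsilon_\ell=R^{-1}\big(\|\Pi(\de\zeta^{(\ell)})\Pi\|_2+\ell\,\|\Pi\zeta^{(\ell)}\Pi\|_2\big).
\]
The operator $\Pi$ is a $1$-projector of rank $\ls R^2$, and compression by $\Pi$ commutes with the dyadic truncations. Therefore Proposition \ref{energybound} at scale $1$ gives $\sum_\ell\varepsilon_\ell^2\ls1$.

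Apply Proposition \ref{core} to $f=f_\rho$ and $g=f_\sigma$, where $\sigma\le\rho\le R$. By \eqref{basic}, we have $\|g(\de\zeta^{(\ell)})f\|_2\ls R\min\{\varepsilon_\ell,\ell/\rho\}$. Also $\|g^+\alpha_\rho f^+\|_{(s)}\ls\|\Pi\alpha_\rho\Pi\|_{(s)}$. Hence $J_1\ls R\eta_\rho$, where
\[
\eta_\rho=\sum_{\ell<\rho}(\ell/\rho)^{1/2}\varepsilon_\ell^{1/2}+\sum_{\ell\ge\rho}(\rho/\ell)^\tau\varepsilon_\ell .
\]
Young's inequality gives $\sum_\rho\eta_\rho^4\ls1$. Using also $\|\Pi A\Pi\|_2\ls R$, we get $J_2\ls R$. Thus
\begin{equation}\label{gram}
\Big|\In(\psi_\rho,\psi_\sigma)+4\|f_\sigma(\de\alpha_\rho)f_\rho\|_2^2\Big|\ls R^2\Big(\eta_\rho+\frac\sigma\rho\log\frac{2\rho}\sigma\Big).
\end{equation}
In particular, $\In(\psi_\rho,\psi_\rho)\le C_1R^2$ with $C_1$ depending only on $d$. On the other hand, by \eqref{witness},
\[
\|f_\sigma(\de\alpha_\rho)f_\rho\|_2\ge|\ip v{(A_j-E_j^\rho)v}|\ge c_0R-C\rho .
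\]
Consequently there is $\delta\in(0,1)$, depending only on $d$, such that
\[
\In(\psi_\rho,\psi_\sigma)\le-\tfrac12c_0^2R^2\qquad\text{whenever}\quad\rho\le\delta R,\quad\eta_\rho\le\delta,\quad\sigma\le\delta\rho .
\]

At most $C\delta^{-4}$ scales have $\eta_\rho>\delta$. So we can select $k\ge c\log R-C$ scales $\rho_1<\dots<\rho_k\le\delta R$ with $\eta_{\rho_i}\le\delta$ and $\rho_i\le\delta\rho_{i+1}$. Since $\In$ is nonnegative,
\[
0\le\In\Big(\sum_i\psi_{\rho_i},\sum_i\psi_{\rho_i}\Big)\le kC_1R^2-\tfrac12k(k-1)c_0^2R^2 .
\]
Therefore $k\le1+2C_1/c_0^2$, and $R\ls1$.
\end{proof}

\section{Analytic regularity}

We return to a projector $P$ satisfying $\mathrm{(P_1)}$ and $\mathrm{(P_2)}$, and put
\[
\Lambda=\max\{K/\gamma,\ \ell_\perp\}.
\]
Let $w$ be an orthonormal basis of $\Ran P$, let $X=PxP$ and $D=D^w$, and let $W:\Ran P\to\mathcal H$ be the inclusion. As a substitute for the Bloch frame, we define
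\[
W(\kappa)=e^{-i\kappa\cdot x}\,W\,e^{i\kappa\cdot D},\qquad P(\kappa)=W(\kappa)W(\bar\kappa)^*=e^{-i\kappa\cdot x}Pe^{i\kappa\cdot x}.
\]
Both families are holomorphic in the tube $\{\kappa\in\C^d:|\im\kappa|<\gamma\}$. Their norms, and those of their derivatives, depend only on $\im\kappa$. In this section $\nabla$ and $\Delta$ denote the ordinary gradient and Laplacian in all $d$ variables $\kappa$. By $\mathrm{(P_1)}$ and Cauchy's estimates,
\begin{equation}\label{cauchy}
\|\nabla P(\kappa)\|\ls\Lambda,\qquad\|\Delta P(\kappa)\|\ls\Lambda^2\qquad\text{for }|\im\kappa|\le\gamma/2 .
\end{equation}
In particular $\|(1-P)xP\|\ls\Lambda$.

\begin{proposition}\label{analytic}
Assume that $D$ satisfies \eqref{EL} and $\|X-D\|\ls\Lambda$. Then $\|W(\kappa)\|\le2$ for $|\im\kappa|\le c/\Lambda$.
\end{proposition}

\begin{proof}
For real $\kappa$ we have $W(\kappa)^*\nabla W(\kappa)=-ie^{-i\kappa\cdot D}(X-D)e^{i\kappa\cdot D}$. By \eqref{EL} this field is divergence free, that is, $W^*\Delta W=-\nabla W^*\cdot\nabla W$. Applying $\Delta$ to $W(\kappa)=P(\kappa)W(\kappa)$, we obtain the harmonic map type equation
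\begin{equation}\label{harm}
\Delta W=(\Delta P)W+2\nabla P\cdot\nabla W-W\,\nabla W^*\cdot\nabla W .
\end{equation}
It extends to the tube, if $W^*$ is read as $W(\bar\kappa)^*$.

For $0\le\beta\le\gamma/2$ put $u(\beta)=\sup_{|\im\kappa|\le\beta}\|\nabla W(\kappa)\|$. This function is finite and continuous, and $\|W(\kappa)\|\le1+\beta u(\beta)$ for $|\im\kappa|\le\beta$. Moreover,
\[
u(0)=\|xW-WD\|\le\|(1-P)xP\|+\|X-D\|\le C_0\Lambda .
\]
Let $|h|\le\beta$ with $\beta>0$, and put $\Phi(k)=W(k+ih)$ for $k\in\R^d$. Then
\[
\nabla\Phi=e^{\beta^2\Delta}\nabla\Phi-\int_0^{\beta^2}\nabla e^{t\Delta}\Delta\Phi\,dt .
\]
In the first term we shift the contour of the convolution, so that $\nabla W$ is evaluated on $\R^d$. The shifted heat kernel has $L^1$ norm $e^{|h|^2/4\beta^2}\le2$, so this term has norm at most $2u(0)$. The second term is $\ls\beta\sup\|\Delta\Phi\|$. By \eqref{cauchy} and \eqref{harm},
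\[
u(\beta)\le2C_0\Lambda+C\beta\big(1+\beta u(\beta)\big)\big(\Lambda+u(\beta)\big)^2 .
\]
Choose $c\le\frac12$ small, and note that $c/\Lambda\le\gamma/2$. For $\beta\le c/\Lambda$, the bound $u(\beta)\le4C_0\Lambda$ then implies $u(\beta)\le3C_0\Lambda$. By continuity the latter holds on the whole interval. Hence $\|W(\kappa)\|\le1+3C_0c\le2$.
\end{proof}

\section{Uniform exponential localization of the minimizers}

We can now prove our main result.

\begin{theorem}\label{main}
Let $d\ge2$, and let $P$ be a projector of any finite rank which satisfies $\mathrm{(P_1)}$ and $\mathrm{(P_2)}$. Let $w_1,\dots,w_m$ be any system of maximally localized Wannier functions for $P$, with centres $r_1,\dots,r_m$. Then, for every $a$,
\begin{equation}\label{eachspread}
\Big(\int|x-r_a|^2|w_a(x)|^2\Big)^{1/2}\le C_d\big(\|(1-P)xP\|+\ell_\perp\big)
\end{equation}
and
\begin{equation}\label{decay}
\int e^{2\beta|x-r_a|}|w_a(x)|^2\le8d,\qquad\beta=\frac{c_d}{\max\{K/\gamma,\ \ell_\perp\}} .
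\end{equation}
The constants $C_d,c_d>0$ depend only on $d$. In particular, for the Schr\"odinger operators of Proposition \ref{CT} on a subset of the plane or of a slab, $\beta$ depends only on $d$, $E_0$, $E_F$, $E_g$ and $\ell_\perp$.
\end{theorem}

\begin{proof}
The tuple $D=D^w$ minimizes \eqref{energy} for $X=PxP$. Since
\[
[X_1,X_2]=Px_2(1-P)x_1P-Px_1(1-P)x_2P,
\]
Theorem \ref{matrix} gives $\|X-D\|\ls\|(1-P)xP\|+\ell_\perp\ls\Lambda$. With \eqref{spread}, this proves \eqref{eachspread}.

Proposition \ref{analytic} now applies. As $W(ih)w_a=e^{h\cdot(x-r_a)}w_a$, it gives $\|e^{h\cdot(x-r_a)}w_a\|\le2$ for $|h|\le c/\Lambda$. Take $\beta=c/(\sqrt d\,\Lambda)$. Then \eqref{decay} follows from the inequality
\[
e^{2\beta|z|}\le\sum_{j=1}^d\big(e^{2\beta\sqrt d\,z_j}+e^{-2\beta\sqrt d\,z_j}\big),\qquad z\in\R^d.\qedhere
\]
\end{proof}

\begin{remark}[\textbf{Three extended directions}]\label{bulk}
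In Theorem \ref{matrix}, the norms $\|X_j\|$ with $j\ge3$ cannot be replaced by square roots of norms of commutators. The three spin-$n$ matrices, divided by $\sqrt n$, have commutators of norm at most one. An index obstruction keeps them at distance of order $\sqrt n$ from every commuting triple, which is the order of their norms. The same obstruction occurs for a quantum Hall state on a large sphere \cite{HL}. An extension of Theorem \ref{main} to samples which are large in three directions therefore needs a further hypothesis, such as time-reversal symmetry. We do not know whether the minimizers are uniformly localized in that case.
\end{remark}

\end{document}
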